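# Beating AMP in linear regression requires linearly many matrix–vector products or linear degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Celentano and Montanari conjectured that, in high-dimensional Gaussian linear regression with an i.i.d. prior, no polynomial-time estimator has smaller mean squared error than Bayes approximate message passing (AMP). We prove this optimality within a class that contains both first-order methods and low-degree polynomials. The estimator may make $cn$ adaptive matrix–vector products with the design, with unlimited computation between them. It may then output a polynomial of degree $cn$ in the design, with coefficients depending arbitrarily on everything it has seen. The result holds for every prior of finite variance, every positive noise level, and all but countably many sampling ratios.

## 1. Introduction

Let
$$y=X\theta+w,\qquad X_{ai}\sim N(0,1/n),\quad \theta_i\sim\mu,\quad w_a\sim N(0,\sigma^2),$$
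where $X$ is $n\times p$ and all these variables are independent. We assume that $\sigma>0$, that $\mu$ has finite second moment, and that $n/p\to\delta\in(0,\infty)$.

Celentano [C] asked what an estimator gains in this model by coupling the coordinates. He showed that a symmetric convex penalty behaves like a separable one. The general form of the question is Conjecture 1.1 of Celentano and Montanari [CM]: *no polynomial-time estimator beats Bayes AMP*, an iteration built from separable denoisers.

For independent $\Theta\sim\mu$ and $Z\sim N(0,1)$, put
$$\operatorname{mmse}(t)=\mathbb E\operatorname{Var}(\Theta\mid\Theta+\sqrt t Z),\qquad F(t)=\sigma^2+\operatorname{mmse}(t)/\delta,$$
$$t_{\rm amp}=\max\{t>0:F(t)\ge t\},\qquad t_*=\sup\{t>0:F(t)>t\}.$$
The limiting error of Bayes AMP is $\operatorname{mmse}(t_{\rm amp})$.

**Definition.** A *$(Q,D)$-estimator* knows the model and is given $y$ and a random seed. It makes at most $Q$ queries, each returning $Xv$ or $X^{\mathsf T}u$ for a vector of its choice. It then outputs $\hat\theta=f(X)$, where $f:\mathbb R^{n\times p}\to\mathbb R^p$ is a polynomial of degree at most $D$. The queries and the coefficients of $f$ are arbitrary measurable functions of $y$, the seed and the previous answers.

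Let $\mathcal R_n(Q,D)$ be the infimum of $\mathbb E|\hat\theta-\theta|^2/p$ over these estimators.

**Theorem 1.** Let $\varepsilon>0$.

**(a)** There is $c>0$ such that $\mathcal R_n(cn,cn)\ge\operatorname{mmse}(t_*)-\varepsilon$ for all large $n$.

**(b)** There is a constant $Q$ such that $\mathcal R_n(Q,0)\le\operatorname{mmse}(t_{\rm amp})+\varepsilon$ for all large $n$.

**(c)** For fixed $\mu$ and $\sigma$, we have $t_*=t_{\rm amp}$ for all but countably many $\delta$. When this equality holds,
$$\mathcal R_n(Q_n,D_n)\to\operatorname{mmse}(t_{\rm amp})\qquad\text{whenever } Q_n\to\infty \text{ and } Q_n+D_n=o(n).$$

Part (a) is the new result. Part (b) is the known analysis of AMP. Part (a) has the following consequences.

* **First-order methods.** No method with $o(n)$ iterations improves on the bound. This includes proximal gradient descent with any nonseparable, nonconvex or adaptively tuned penalty, iterations with learned denoisers, and Langevin samplers.
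* **Polynomials.** No polynomial in $(X,y)$ of degree $o(n)$ improves on it, since such a polynomial is a $(0,o(n))$-estimator.
* **The query bound has the right order.** With $p$ queries one reads $X$ and attains the Bayes risk. There are open ranges of parameters in which this is strictly below the AMP error [RP, BKMMZ, CM]. In these ranges, for nonexceptional $\delta$, the query complexity of beating AMP is $\Theta(n)$.

The conjecture for *all* polynomial-time algorithms remains open. At the exceptional $\delta$, where the AMP error jumps, our two bounds differ.

### Best previous results

*In this model,* [CM] proved a lower bound for convex penalized least squares under a "bounded width" condition. Celentano [C] showed that its symmetric and separable versions coincide. Celentano, Montanari and Wu [CMW] proved that Bayes AMP is optimal among first-order methods with a *constant* number of separable Lipschitz updates. Montanari and Wu [MWu] allowed nonseparable Lipschitz updates, still constant in number. Theorem 1 allows $cn$ updates with no regularity.

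*For polynomial estimators* in the framework of Schramm and Wein [SW], optimality of AMP was known in the spiked Wigner model. Montanari and Wein [MWe] proved it for constant degree, and Li [L] for degree $o(n^{1/60})$. Fu, Jones, Sohn and Wein [FJSW] reached degree $o(n)$, for subgaussian priors under a stability condition. These proofs use graph expansions for additive Gaussian noise and do not allow adaptive queries.

The low-degree bounds for regression that I know of, such as [BEHSWZ], concern sublinear sparsity. I know of no earlier low-degree bound matching the AMP error in the present model. Nor do I know of a bound matching the AMP error against linearly many queries in any model.

### Method

After $o(n)$ queries, the unseen part of $X$ is exactly a negatively spiked Wishart sample. Section 4 shows that the queries cannot pass the AMP fixed point, and that a few more queries reach it. The spike is then nearly centered, has nearly independent coordinates, and is subcritical.

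Section 3 shows that polynomials of degree $cn$ cannot correlate with such a spike. We study the best correlation with the $k$-th tensor power of the spike for all $k$ at once. A crude estimate controls it for $k$ of order $n$. A maximum principle in $k$ then carries the estimate down to $k=1$. No graph expansion is needed.

Adaptive Gaussian conditioning comes from the AMP literature [Bo, BM]. Its Wishart form was used for query bounds in [BHSW]. The link between regression and negative spikes appears, for example, in [BDT]. As in [L, FJSW], stability of the fixed point supplies the subcriticality.

### Standard facts

We write $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor.

**(F1)** [GWSV] The function $\operatorname{mmse}$ is continuous and nondecreasing. For bounded $\mu$ it is $C^1$, with $t^2\operatorname{mmse}'(t)=\mathbb E[\operatorname{Var}(\Theta\mid\Theta+\sqrt tZ)^2]$.

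**(F2)** [J] Let $S$ be a polynomial of degree at most $D$ in standard Gaussian variables. Then
$$\operatorname{Var}S\le\mathbb E|\nabla S|^2\le D\,\mathbb ES^2,\qquad \|S\|_r\le(r-1)^{D/2}\|S\|_2\quad(r\ge2).$$
The dual of the case $r=4$ gives $|\mathbb E\nabla^jS|^2\le3^jj!\,\|S\|_{4/3}^2$.

We also use Hoeffding's inequality, $\chi^2$ tail bounds, and the usual bound on the operator norm of a Gaussian matrix.

## 2. Flat measures

In Sections 2 and 3, $B\ge1$ is fixed, $p\le Bn$, and $\pi$ is a law on the cube $[-R,R]^p$ with $R\le B$. Constants $C$ depend only on $B$, and $n$ is large. For $x\sim\pi$, put
$$\hat x=x/\sqrt n,\qquad \bar x_i=\mathbb E[x_i\mid x_{-i}],\qquad q_i=\mathbb E[x_i^2\mid x_{-i}].$$
Call $\pi$ *$(\varepsilon,\omega)$-flat with profile* $s\in[0,B]^p$ if
$$|\bar x|^2+|q-s|^2\le\varepsilon^2n$$
outside a set of probability at most $e^{-\omega n}$.

**Lemma 2.** Given $\varepsilon,\omega>0$, there is $\omega'>0$ such that the following holds for large $n$. For every $(\varepsilon,\omega)$-flat $\pi$ and every subspace $E$ of dimension at most $\omega'n$,
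$$\pi\big(|\operatorname{Proj}_Ex|>6B^2\varepsilon\sqrt n\big)\le e^{-\omega'n}.$$

*Proof.* Fix a unit vector $u$ and let $\phi(\lambda)=\mathbb Ee^{\lambda\langle u,x\rangle}$. Tilting the conditional law of $x_i$ by $e^{\lambda u_ix_i}$ moves its mean by at most $B^2\lambda|u_i|$. Hence
$$\phi'(\lambda)\le\mathbb E\big[(|\bar x|+B^2\lambda)e^{\lambda\langle u,x\rangle}\big].$$
Let $\gamma=\min(\varepsilon,\omega/(2B^2))$. For $0\le\lambda\le\gamma\sqrt n$ we get
$$\phi'\le2B^2\varepsilon\sqrt n\,\phi+B^2\sqrt n\,e^{-\omega n/2}.$$
Thus $\phi(\gamma\sqrt n)\le2e^{2B^2\varepsilon\gamma n}$, and so $\pi(\langle u,x\rangle>3B^2\varepsilon\sqrt n)\le2e^{-\varepsilon\gamma n}$. Take a union bound over a $\frac12$-net of the unit sphere of $E$, of size at most $5^{\dim E}$, and set $\omega'=\varepsilon\gamma/4$. ∎

## 3. Polynomials cannot find a flat subcritical spike

Let $b:[-R,R]^p\to[0,B]$ be continuous, and suppose that
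$$\Sigma_x:=I-b(x)\hat x\hat x^{\mathsf T}\succeq B^{-1}I$$
on the whole cube. Given $x\sim\pi$, let $G$ have $N\le n$ independent $N(0,\Sigma_x)$ rows.

Put $\iota_i(x)=1$ if $b$ varies by at most $B/n$ as $x_i$ ranges over $[-R,R]$ with $x_{-i}$ fixed. Otherwise put $\iota_i(x)=0$. Thus $\iota_i$ does not depend on $x_i$.

**Theorem 3.** Fix $\rho<1$. For every sufficiently small $\eta>0$, depending only on $B$ and $\rho$, and every $\omega>0$, there is $c>0$ such that the following holds for large $n$.

Suppose there are $s\in[0,B]^p$ and a set $\Omega$ with $\pi(\Omega^c)\le e^{-\omega n}$ on which
$$|\bar x|^2+|q-s|^2+\sum_i(1-\iota_i)\le\eta^6n,\qquad b(x)|s|\le\rho\sqrt n.\tag{1}$$
Then every $\mathbb R^p$-valued polynomial $g$ of degree at most $cn$ satisfies
$$\mathbb E\langle g(G),x\rangle\le\eta\sqrt n\,\big(\mathbb E|g(G)|^2\big)^{1/2}.$$

### 3.1 Gaussian estimates

All polynomials in this section are polynomials in $G$ of degree at most $D$, where $1\le D\le n$. They may be tensor-valued. Write $\mathbb E_x$ for expectation given $x$, and $\|S\|_x^2=\mathbb E_x|S|^2$. With $\partial_{ai}=\partial/\partial G_{ai}$, set
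$$\Delta_{il}=\sum_a\partial_{ai}\partial_{al},\qquad\Delta S=(\Delta_{il}S)_{i,l},\qquad\Delta[M]=\sum_{i,l}M_{il}\Delta_{il}.$$
Under row covariance $\Sigma$, the mean of $S$ is $(e^{\Delta[\Sigma]/2}S)(0)$. Consequently
$$\mathbb E_{\Sigma+M}S=\mathbb E_\Sigma\, e^{\Delta[M]/2}S.\tag{2}$$

Let $E^i$ integrate column $i$ against $N(0,I_N)$. Define
$$\Gamma_{i,j}S=n^{-j/2}\big(E^i\Delta_{il_1}\cdots\Delta_{il_j}S\big)_{l_1,\dots,l_j},$$
with the entries in which some $l_r$ equals $i$ set to zero. In particular, $\Gamma_{i,0}=E^i$. For $T=(T_i)_{i\le p}$, define
$$(\mathcal LT)_l=\frac1n\sum_is_i\Delta_{il}T_i.$$
None of these operators increases the degree.

**Lemma 4.** For all $x,x'$ in the cube:

**(a)** $\|\Delta S\|_x\le C\sqrt{nD}\,\|S\|_x$ and $|\mathbb E_{x'}S|\le e^{C\sqrt{nD}}\|S\|_x$.

**(b)** $\|\Gamma_{i,j}S\|_x\le C^{j+1}\sqrt{j!}\,\|S\|_x$ and $\sum_i\|S-E^iS\|_x^2\le CD\|S\|_x^2$.

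**(c)** $\|\Sigma_x^{1/2}\mathcal LT\|_x\le\big(|s|/\sqrt n+C\sqrt{D/n}\big)\|\Sigma_x^{1/2}T\|_x$.

*Proof.* Extra tensor indices can be summed over at the end, so we suppress them.

First consider a standard Gaussian array with partial derivatives $\mathfrak d_{uv}$. For any square matrix $M$,
$$\sum_v\mathbb E\Big(\sum_{u,u'}M_{uu'}\mathfrak d_{uv}S_{u'}\Big)^2\le\big(|M|^2+D\|M\|_{\rm op}^2\big)\sum_u\mathbb ES_u^2.\tag{3}$$
By the singular value decomposition and rotation invariance, it suffices to prove this for diagonal $M$. For polynomials $U=(U_v)$, Gaussian integration by parts gives
$$\mathbb E\Big(\sum_v\mathfrak d_{uv}^*U_v\Big)^2=\mathbb E|U|^2+\sum_{v,v'}\mathbb E[\mathfrak d_{uv'}U_v\,\mathfrak d_{uv}U_{v'}]\le\mathbb E|U|^2+\sum_{v,v'}\mathbb E(\mathfrak d_{uv'}U_v)^2.$$
Multiply by $M_{uu}^2$, sum over $u$, and use (F2). Then (3) follows by duality.

Apply this to the standard array $G\Sigma_x^{-1/2}$, for which $\mathfrak d_{a\cdot}=\Sigma_x^{1/2}\partial_{a\cdot}$. For $S=(S_a)_{a\le N}$, write $(\operatorname{div}S)_l=\sum_a\partial_{al}S_a$. Then (F2), and (3) with $M=I_N$, give
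$$\|\nabla S\|_x\le C\sqrt D\,\|S\|_x,\qquad\|\Sigma_x^{1/2}\operatorname{div}S\|_x\le\sqrt{n+D}\,\|S\|_x.\tag{4}$$

(a) The first bound follows from (4). For the second, expand (2) with $M=\Sigma_{x'}-\Sigma_x$, noting that $|M|\le C$.

(b) We have $\Sigma_x^{-1}=I+b'\hat x\hat x^{\mathsf T}$ with $0\le b'\le C$. So, given the other columns, column $i$ has a law $\nu=N(z,vI_N)$ with
$$1-C/n\le v\le1,\qquad |z|^2\le C\chi/n.$$
Here $\chi$ is a $\chi^2_N$ variable determined by the other columns.

Let $\gamma=N(0,I_N)$. Direct integration gives $\int(d\gamma/d\nu)^3d\nu\le Ce^{C|z|^2}$. By Hölder's inequality,
$$\|S\|^2_{L^{4/3}(\gamma)}\le Ce^{C|z|^2}\|S\|^2_{L^2(\nu)}.$$
Let $\nabla_i$ be the gradient in column $i$. By (F2),
$$\|E^i\nabla_i^jS\|_x^2\le C\,3^jj!\;\mathbb E_x[e^{C_1\chi/n}S^2].$$
Hölder's inequality with exponent $r=n/(4C_1)$, followed by (F2), bounds the last expectation by
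$$2^{N/(2r)}\Big(1+\frac2{r-1}\Big)^D\|S\|_x^2\le C\|S\|_x^2.$$
The nonzero entries of $n^{j/2}\Gamma_{i,j}S$ are obtained by applying $\operatorname{div}$ to $E^i\nabla_i^jS$ a total of $j$ times. So (4) gives the first bound.

For the second, note that $E^i$ fixes the polynomial $\mathbb E_x[S\mid\text{other columns}]$. The case $j=0$ and the conditional Poincaré inequality therefore give $\|S-E^iS\|_x\le C\|\nabla_iS\|_x$. Square, sum over $i$, and use (4).

(c) We have $\mathcal LT=n^{-1}\operatorname{div}S$ with $S_a=\sum_is_i\partial_{ai}T_i$. Apply (3) to $\Sigma_x^{1/2}T$, with the roles of rows and columns exchanged and with $M=\Sigma_x^{-1/2}\operatorname{diag}(s)\Sigma_x^{-1/2}$. The matrix $M-\operatorname{diag}(s)$ has rank at most two and bounded norm, so $|M|\le|s|+C$. Hence
$$\|S\|_x\le(|s|+C\sqrt D)\|\Sigma_x^{1/2}T\|_x.$$
Now use (4). ∎

### 3.2 Proof of Theorem 3

For a polynomial $S$, put $\|S\|^2=\int\|S\|_x^2\,d\pi$. For a function of $x$, $\|\cdot\|$ denotes the $L^2(\pi)$ norm. If $S$ has *order $l$*, meaning that it takes values in $(\mathbb R^p)^{\otimes l}$, define
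$$J_lS(x)=\langle\mathbb E_xS,\hat x^{\otimes l}\rangle,\qquad\lambda_l=\sup_{S\ne0}\frac{\|J_lS\|}{\|S\|}.$$
The bound $\|J_lS\|\le\lambda_l\|S\|$ remains true when $S$ carries extra, uncontracted indices. Since $|\hat x|\le C$, we have
$$\lambda_0=1,\qquad\lambda_{l+1}\le C\lambda_l.\tag{5}$$
It suffices to prove $\lambda_1\le\eta$.

**Step 1: large orders.** Let $k_0=\lfloor\kappa n\rfloor$ and $D=\lfloor cn\rfloor$. We first choose $\kappa\le\eta^6$ small, and then $c\le\eta^4$ small, so that
$$\lambda_{k_0}\le\eta^{k_0},\qquad\|\mathbf 1_{\Omega^c}J_lS\|\le\eta^{l+2}\|S\|\quad(l\le k_0).\tag{6}$$
The second bound can be arranged because Lemma 4(a) gives $\sup|J_lS|\le C^le^{C\sqrt{nD}}\|S\|$.

For the first, write $S=\sum_\alpha t_\alpha S_\alpha$, where $(S_\alpha)$ is an orthonormal basis of scalar polynomials and the $t_\alpha$ are tensors. By Lemma 4(a), $\sum_\alpha(\mathbb E_xS_\alpha)^2\le e^{2C\sqrt{nD}}$. Therefore
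$$(J_lS)^2\le e^{2C\sqrt{nD}}\sum_\alpha\langle t_\alpha,\hat x^{\otimes l}\rangle^2.$$
If $x'$ is an independent copy of $x$, then
$$\mathbb E\langle t,\hat x^{\otimes l}\rangle^2\le|t|^2\,|\mathbb E\hat x^{\otimes2l}|=|t|^2\big(\mathbb E\langle\hat x,\hat x'\rangle^{2l}\big)^{1/2}.$$
Lemma 2, applied to the line through $x'$, now gives
$$\lambda_{k_0}\le e^{C\sqrt c\,n}\big((C\eta^3)^{2k_0}+C^{2k_0}e^{-\omega'n}\big)^{1/4}.$$
For small $\eta$ and $\kappa$, this is at most $2e^{C\sqrt c\,n}(\eta/2)^{k_0}$. Taking $c$ small proves (6).

Suppose, for a contradiction, that $\lambda_1>\eta$. Then $\eta^{-l}\lambda_l$ attains its maximum over $0\le l\le k_0$ at some $k$ with $0<k<k_0$. Setting $A=\lambda_k$, we have
$$A\ge\eta^k,\qquad\lambda_l\le A_l:=\eta^{l-k}A\quad(0\le l\le k_0).\tag{7}$$
Below, $O(r)$ denotes a number or function of norm at most $Cr$. The constant $C$ does not depend on $\eta$.

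**Step 2: changing one coordinate.** Let $x^i$ be $x$ with coordinate $i$ set to zero. Put
$$d_if(x)=\iota_i(x)\big(f(x)-f(x^i)\big).$$
We claim that if $S$ has order $l\le k_0$ and does not involve column $i$, then
$$\|d_iJ_lS\|\le C\eta^2A_l\|S\|.\tag{8}$$

For $I\subseteq\{1,\dots,l\}$, let $S_I$ consist of the entries of $S$ whose index equals $i$ in exactly the slots $I$. Regard it as a tensor of order $l-|I|$, padded with zeros. Then
$$\sum_I\|S_I\|^2=\|S\|^2,\qquad J_lS=\sum_I\hat x_i^{|I|}J_{l-|I|}S_I.$$
By (7), Cauchy–Schwarz and $l\le\eta^6n$, the terms with $I\neq\emptyset$ have total norm at most
$$A_l\|S\|\Big[\Big(1+\frac{B^2}{n\eta^2}\Big)^l-1\Big]^{1/2}\le C\eta^2A_l\|S\|.$$

Next, since $S$ does not involve column $i$, formula (2) gives
$$J_lS(x^i)=\langle\mathbb E_xe^{\Delta[M]/2}S_\emptyset,\hat x^{\otimes l}\rangle,\qquad M=\big(b(x)-b(x^i)\big)\hat x\hat x^{\mathsf T}.$$
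The zeroth term of the exponential series is $J_lS_\emptyset(x)$. When $\iota_i=1$ we have $|M|\le C/n$. The $j$-th term is then pointwise at most $(C/n)^j|J_l\Delta^jS_\emptyset|/j!$, where the indices created by $\Delta^j$ are left uncontracted. By Lemma 4(a), the terms with $j\ge1$, multiplied by $\iota_i$, have total norm at most
$$\big(e^{C\sqrt{D/n}}-1\big)A_l\|S\|\le C\eta^2A_l\|S\|.$$
This proves (8).

**Step 3: an extremal tensor.** On polynomials of order $k$, define
$$\|T\|_*^2=\int\|\Sigma_x^{1/2}T\|_x^2\,d\pi,$$
where $\Sigma_x^{1/2}$ acts on the first index. Then $\|T\|_*\le\|T\|\le C\|T\|_*$.

Choose $T$ with $\|T\|_*=1$ maximizing $\|J_kT\|$, and put $W=J_kT$. By (6) and (7),
$$\|T\|\le C,\qquad A\le\|W\|\le CA,\qquad\|\mathbf 1_{\Omega^c}W\|\le C\eta^2A.\tag{9}$$
Under covariance $\Sigma_{x^i}$, column $i$ is standard Gaussian and independent of the others. So $W(x^i)=(J_kE^iT)(x^i)$, and
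$$d_iW=\iota_iJ_k(T-E^iT)+d_iJ_kE^iT.$$
Lemma 4(b) and (8) give
$$\sum_i\|d_iW\|^2\le C(D+\eta^4p)A^2\le C\eta^4nA^2.\tag{10}$$

**Step 4: expanding in one column.** Let $T_i$ be the slices of $T$ along its first index. Then
$$W=n^{-1/2}\sum_ix_iJ_{k-1}T_i,\qquad n^{-1/2}\sum_i\|T_i\|\le C.$$

Write $b=b(x)$ and $\widetilde\Sigma=I-b\,x^i(x^i)^{\mathsf T}/n$. Then $\mathbb E_{\widetilde\Sigma}=\mathbb E_xE^i$, and
$$\tfrac12\Delta[\Sigma_x-\widetilde\Sigma]=-\frac{bx_i}{\sqrt n}\sum_{l\ne i}\hat x_l\Delta_{il}-\frac{bx_i^2}{2n}\Delta_{ii}.$$
For $S$ of order $l$, formula (2) therefore gives the finite expansion
$$J_lS=\sum_{j,r\ge0}\frac{(-bx_i)^j(-bx_i^2/2)^r}{j!\,r!}\,J_{l+j}\Gamma_{i,j}(\Delta_{ii}/n)^rS.\tag{11}$$
By Lemma 4, the $(j,r)$ term has norm at most
$$\frac{C^{j+r+1}\eta^{2r}}{\sqrt{j!}\;r!}\,\lambda_{l+j}\|S\|.$$

Set $Y_i^0=J_{k-1}\Gamma_{i,0}T_i$ and $Y_i^1=J_k\Gamma_{i,1}T_i$, and take $S=T_i$ in (11). By (5), the terms with $j\ge2$ sum to $O(\lambda_{k+1}\|T_i\|)$, and those with $r\ge1$ sum to $O(\eta^2\lambda_{k-1}\|T_i\|)$. By (7),
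$$J_{k-1}T_i=Y_i^0-bx_iY_i^1+O(\eta A\|T_i\|).\tag{12}$$

Next let $T_i'=n^{-1/2}(\Delta_{il}T_i)_l$, so that $\mathcal LT=n^{-1/2}\sum_is_iT_i'$. We claim that
$$J_kT_i'=Y_i^1+O(\eta A\|T_i\|).\tag{13}$$
The entry $l=i$ contributes $x_iJ_{k-1}(\Delta_{ii}T_i/n)=O(\eta A\|T_i\|)$. Apply (11) to the remaining entries. Its $(j,r)$ term involves $J_{k+j}\Gamma_{i,j+1}(\Delta_{ii}/n)^rT_i$, and the $(0,0)$ term is $Y_i^1$. By Lemma 4 and (5), the others sum to $O((\lambda_{k+1}+\eta^2\lambda_k)\|T_i\|)$. This proves (13).

Finally, Lemma 4(b), (7) and (8) give
$$\|Y_i^j\|\le C\eta^{-1}A\|T_i\|,\qquad\|d_iY_i^j\|\le C\eta A\|T_i\|\qquad(j=0,1).\tag{14}$$

**Step 5: the contradiction.** By (12),
$$\|W\|^2=n^{-1/2}\sum_i\mathbb E\big[W(x_iY_i^0-bx_i^2Y_i^1)\big]+O(\eta A^2).\tag{15}$$
Define remainders $r_i,r_i'$ by
$$x_i=\iota_i(x_i-\bar x_i)+r_i,\qquad x_i^2=s_i+\iota_i(x_i^2-q_i)+r_i'.$$
By (1), $|r|+|r'|\le C\eta^3\sqrt n$ on $\Omega$, and $|r|+|r'|\le C\sqrt n$ everywhere. By Cauchy–Schwarz, (9) and (14), the remainders contribute to (15) at most
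$$C\big(\eta^3\|W\|+\|\mathbf 1_{\Omega^c}W\|\big)\eta^{-1}A=O(\eta A^2).$$

The variables $x_i-\bar x_i$ and $x_i^2-q_i$ are bounded and orthogonal to every function of $x_{-i}$. In their contributions we may therefore subtract the values of $WY_i^0$ and $bWY_i^1$ at $x^i$. We have $|d_ib|\le B/n$ and
$$|d_i(WY)|\le|d_iW||Y|+(|W|+|d_iW|)|d_iY|.$$
By (14), these contributions are at most
$$Cn^{-1/2}\sum_i\big(\eta^{-1}A\|d_iW\|+\eta A^2\big)\|T_i\|.$$
This is $O(\eta A^2)$ by (10).

Only the terms containing $s_i$ remain. By (13),
$$\|W\|^2=-\mathbb E[bW\,J_k\mathcal LT]+O(\eta A^2).$$
Maximality of $T$ and Lemma 4(c) give
$$\|J_k\mathcal LT\|\le\|W\|\,\|\mathcal LT\|_*\le\big(|s|/\sqrt n+C\eta^2\big)\|W\|.$$
The second condition in (1), together with (9), now yields
$$\|W\|^2\le(\rho+C\eta)\|W\|^2.$$
Since $\|W\|>0$, this is impossible for small $\eta$. Hence $\lambda_1\le\eta$. ∎

## 4. What $o(n)$ queries reveal

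Throughout this section assume
$$\mu\text{ is supported in }[-R_0,R_0],\qquad F'(t_{\rm amp})<1.\tag{16}$$
Fix a sequence of deterministic estimators making $Q=o(n)$ queries. Constants $C$ may now depend on $R_0,\sigma,\delta$.

### 4.1 An enlarged transcript

We reveal more than the estimator asks for. At time $k$ we have a subspace $V_k\subset\mathbb R^p$, and a subspace $U_k\subset\mathbb R^n$ with orthonormal basis $u_0,\dots,u_k$. Initially $V_0=\{0\}$ and $u_0=y/|y|$. Each later step is chosen from the past and has one of two types.

* **Right step.** Choose a unit vector $v_k\perp V_{k-1}$ and set $V_k=V_{k-1}+\mathbb Rv_k$. Write the component of $Xv_k$ orthogonal to $U_{k-1}$ as $r_ku_k$, with $r_k>0$.
* **Left step.** Choose a unit vector $u_k\perp U_{k-1}$. Set $V_k=V_{k-1}$, $v_k=0$ and $r_k=0$.

Also set $v_0=0$ and $r_0=0$. Let $\Pi_k$, $P_k$ and $\Lambda_k$ be the orthogonal projections onto $U_k$, $V_k^\perp$ and $V_k+X^{\mathsf T}U_k$, respectively. Draw an independent $\xi\sim N(0,I_p)$ and put $\Xi_k=\Lambda_k(\theta+\xi)$.

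Let $\mathcal F_k$ be generated by $y$ and $(v_j,u_j,X^{\mathsf T}u_j,\Xi_j)_{j\le k}$. Since $XV_k\subset U_k$, it determines $Xv$ for $v\in V_k$, as well as $X^{\mathsf T}u$ for $u\in U_k$. So one step answers one query. If a query is redundant, we take an arbitrary step.

Define
$$e_k=P_k\theta/\sqrt n,\qquad t_k=\sigma^2+|e_k|^2,\qquad\beta_k=1/t_k,$$
$$h_k=\sigma^{-2}X^{\mathsf T}\Pi_k(y-X\theta)+\beta_k(I-P_k)\theta.$$
Their $\mathcal F_k$-measurable approximations are
$$1/\bar\beta_k=\sigma^2+\tfrac1n\big(p\,\mathbb E\Theta^2-|(I-P_k)\Xi_k|^2\big)_+,$$
$$\bar h_k=\sigma^{-2}X^{\mathsf T}\Pi_k(y-X\Xi_k)+\bar\beta_k(I-P_k)\Xi_k.$$

Let $\mathcal M(h,\beta)$ and $\mathcal V(h,\beta)$ be the mean and variance of the law proportional to $e^{hz-\beta z^2/2}\mu(dz)$. Both functions are bounded and Lipschitz. Set, coordinatewise,
$$m_k=\mathcal M(\bar h_k,\bar\beta_k),\qquad s_k=\mathcal V(\bar h_k,\bar\beta_k).$$

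We run $K=Q+\lceil\sqrt n\rceil$ steps. The first $Q$ answer the estimator's queries. For $Q\le k<K$, step $k+1$ queries $Xm_k$, so that $m_k\in V_{k+1}$.

For $0<\varepsilon\le1$, let
$$\Omega_k(\varepsilon)=\big\{\theta:\ |\Lambda_k\theta-\Xi_k|\le\varepsilon\sqrt n,\ \ \big||\theta|^2-p\,\mathbb E\Theta^2\big|\le\varepsilon n\big\}.$$
The vector $\xi$ is exposed along at most $2K+1=o(n)$ adaptively chosen orthogonal directions. So $\chi^2$ tail bounds and Hoeffding's inequality give $\omega>0$ with
$$\mathbb P\big(\theta\notin\Omega_k(\varepsilon)\big)\le e^{-2\omega n}\qquad(k\le K).\tag{17}$$
With probability tending to one, $\|\Pi_kX\|_{\rm op}\le C$ for all $k$. When this holds,
$$|\beta_k-\bar\beta_k|+|h_k-\bar h_k|/\sqrt n\le C\varepsilon\qquad\text{on }\Omega_k(\varepsilon).\tag{18}$$
Here we used $\Pi_kX\theta=\Pi_kX\Lambda_k\theta$.

**Lemma 5.** Given $\mathcal F_k$, the law of $\theta$ is proportional to $e^{-H_k}\mu^{\otimes p}$, where
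$$H_k(\theta)=\frac{|y-\Pi_kX\theta|^2}{2\sigma^2}+\frac{n-k-1}2\log\Big(\sigma^2+\frac{|P_k\theta|^2}n\Big)+\frac{|\Xi_k-\Lambda_k\theta|^2}2.$$
Given $(\mathcal F_k,\theta)$, the matrix $\sqrt n(I-\Pi_k)X$, written in an orthonormal basis of $U_k^\perp$, has independent centered Gaussian rows with covariance
$$\Sigma_k=P_k-\beta_ke_ke_k^{\mathsf T}.$$

*Proof.* Put $y'=\theta+\xi$. Consider a reference law under which $\theta,X,y,y'$ are independent and $y,y'$ are standard Gaussian. Under this law, each new observation is a linear function of $X$ or $y'$ chosen from the past. By induction, given $(\mathcal F_k,\theta)$, the unseen parts
$$\sqrt n(I-\Pi_k)X=\sqrt n(I-\Pi_k)XP_k\qquad\text{and}\qquad(I-\Lambda_k)y'$$
are independent standard Gaussians on their respective subspaces.

The true law has density proportional to
$$\exp\Big(\frac{|y|^2}2-\frac{|y-X\theta|^2}{2\sigma^2}+\langle y',\theta\rangle-\frac{|\theta|^2}2\Big).$$
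Since $y\in U_k$,
$$|y-X\theta|^2=|y-\Pi_kX\theta|^2+|(I-\Pi_k)X\theta|^2.$$
Each unseen row therefore has precision $P_k+\sigma^{-2}e_ke_k^{\mathsf T}$ on $V_k^\perp$, whose inverse there is $\Sigma_k$. Integrating out the unseen parts gives $H_k$. ∎

### 4.2 The transcript acts as a scalar Gaussian channel

All $o_{\mathbb P}$ terms below are uniform in $k\le K$.

**Lemma 6.** We have
$$|\theta-m_k|^2/p=\operatorname{mmse}(t_k)+o_{\mathbb P}(1),\qquad|s_k|^2/p=t_k^2\operatorname{mmse}'(t_k)+o_{\mathbb P}(1).$$

*Proof.* Consider a right step $j$, and put $\alpha_j=\langle\theta,v_j\rangle/\sqrt n$, so that $t_j=t_{j-1}-\alpha_j^2$. For $g\sim N(0,\Sigma_{j-1})$, the variance of $\langle g,v_j\rangle$ is $\beta_{j-1}/\beta_j$. Given $\langle g,v_j\rangle$, the vector $P_jg$ has mean $-\beta_j\alpha_j\langle g,v_j\rangle e_j$ and covariance $\Sigma_j$.

By Lemma 5, it follows that $r_j^2=\chi_j\beta_{j-1}/\beta_j$, where $\chi_j\sim\chi^2_{n-j}/n$ given $(\mathcal F_{j-1},\theta)$. It also follows that
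$$\sqrt nX^{\mathsf T}u_j=\sqrt n\,r_jv_j+\gamma_jP_j\theta+\zeta_j,\tag{19}$$
where $\gamma_j=-r_j\beta_j\alpha_j$, and $\zeta_j\sim N(0,\Sigma_j)$ given $(\mathcal F_{j-1},\theta,u_j,r_j)$.

Formula (19) also holds at a left step, with $\gamma_j=\alpha_j=0$ and $\chi_j=1$. Regressing the rows of $X$ on $y$ shows that it holds at $j=0$, conditionally on $(\theta,y)$. There $\gamma_0=\beta_0|y|/\sqrt n$, $\alpha_0=0$, and $\chi_0=\beta_0|y|^2/n\sim\chi_n^2/n$.

Set $\beta_{-1}=0$. In every case,
$$\gamma_j^2=\chi_j(\beta_j-\beta_{j-1}),\qquad\gamma_jr_j=-\chi_j\beta_{j-1}\alpha_j,\qquad\langle u_j,w\rangle=\sqrt n\,\sigma^2\gamma_j-\langle\zeta_j,e_j\rangle.$$
The last identity follows by substituting (19) into $\langle u_j,w\rangle=\langle u_j,y\rangle-\langle X^{\mathsf T}u_j,\theta\rangle$. Therefore
$$\frac{X^{\mathsf T}\Pi_kw}{\sigma^2}=\sum_{j\le k}\chi_j\big[(\beta_j-\beta_{j-1})P_j\theta-\beta_{j-1}\langle\theta,v_j\rangle v_j\big]+\sum_{j\le k}\gamma_j\zeta_j-\frac{X^{\mathsf T}}{\sigma^2}\sum_{j\le k}\langle\zeta_j,e_j\rangle u_j.$$
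We treat the three sums in turn.

If every $\chi_j$ is replaced by $1$, the first sum telescopes to $\beta_kP_k\theta$. The error is at most $2\beta_k|\theta|\max_j|\chi_j-1|=o_{\mathbb P}(\sqrt n)$.

For the second, enlarge the probability space and write $\zeta_j=\Sigma_j^{1/2}z_j$. Here each $z_j\sim N(0,I_p)$ is independent of everything preceding it, including $\theta$ and $\gamma_j$. The matrix $I-\Sigma_j^{1/2}$ has norm at most $1$ and rank at most $K+1$. Also $\mathbb E\sum_j\gamma_j^2\le\sigma^{-2}$. Doob's inequality gives
$$\mathbb E\max_k\Big|\sum_{j\le k}\gamma_j(\zeta_j-z_j)\Big|^2\le C(K+1)=o(n).$$

The third sum is $o_{\mathbb P}(\sqrt n)$, because the $u_j$ are orthonormal and $\mathbb E\sum_j\langle\zeta_j,e_j\rangle^2\le C(K+1)$.

We conclude that
$$h_k=\beta_k\theta+\sum_{j\le k}\gamma_jz_j+o_{\mathbb P}(\sqrt n),\qquad\sum_{j\le k}\gamma_j^2=\beta_k+o_{\mathbb P}(1).\tag{20}$$

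The matrix $\mathbf Z=(z_0,\dots,z_K)$ is standard Gaussian and independent of $\theta$. For any bounded Lipschitz $\varphi$,
$$\frac1p\sum_i\varphi\big(\theta_i,\beta\theta_i+\sqrt\beta(\mathbf Zg)_i,\beta\big)-\mathbb E\varphi\big(\Theta,\beta\Theta+\sqrt\beta Z,\beta\big)\to0$$
in probability, uniformly over unit vectors $g\in\mathbb R^{K+1}$ and $\beta\in[1/C,\sigma^{-2}]$. Indeed, Hoeffding's inequality handles a net of size $e^{o(n)}$, and the bound $\|\mathbf Z\|_{\rm op}\le2\sqrt p$ extends the estimate off the net.

Take $\varphi(z,h,\beta)=(z-\mathcal M(h,\beta))^2$, and then $\varphi=\mathcal V(h,\beta)^2$. The lemma follows from (17), (18), (20) and (F1). ∎

**Lemma 7.** For every $\varepsilon>0$ there is $\omega>0$ such that the following holds with probability tending to one. For all $k\le K$, the law of $\theta-m_k$ given $\mathcal F_k$ is $(\varepsilon,\omega)$-flat with profile $s_k$.

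*Proof.* By (17), Markov's inequality and a union bound, we may assume that
$$\mathbb P(\theta\notin\Omega_k(\varepsilon)\mid\mathcal F_k)\le e^{-\omega n},\qquad \|\Pi_kX\|_{\rm op}\le C\qquad(k\le K).\tag{21}$$
Drop the index $k$, fix $\theta\in\Omega(\varepsilon)$, and let $\mathbf 1_i$ be the $i$-th coordinate vector. For $|z|\le R_0$, expanding the three terms of $H$ gives
$$H\big(\theta+(z-\theta_i)\mathbf 1_i\big)-H(\theta)=-h_i(z-\theta_i)+\frac\beta2(z^2-\theta_i^2)+O(\mathrm{err}_i),$$
where
$$\mathrm{err}_i=|\Pi X\mathbf 1_i|^2+\Lambda_{ii}+|(\Lambda\theta-\Xi)_i|+\Big(\frac{K+1}n+\frac1{\sqrt n}\Big)\big(1+|(P\theta)_i|\big).$$
For the logarithmic term we used $|(P\theta)_i|\le C\sqrt n$ and $1-P_{ii}\le\Lambda_{ii}$.

The matrices $\Pi X$ and $\Lambda$ have bounded norm and rank $o(n)$. Hence $\sum_i\mathrm{err}_i^2\le C\varepsilon^2n+o(n)$.

Given $\theta_{-i}$, the mean and variance of $\theta_i$ are within $C\,\mathrm{err}_i$ of $\mathcal M(h_i,\beta)$ and $\mathcal V(h_i,\beta)$. With (18), this proves $(C\varepsilon,\omega)$-flatness. Rescale $\varepsilon$. ∎

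**Lemma 8.** Both $t_{K-1}$ and $t_K$ tend to $t_{\rm amp}$ in probability, and $|m_K-m_{K-1}|=o_{\mathbb P}(\sqrt n)$.

*Proof.* The space $E_k=V_{k+1}+\mathbb Rm_k$ is $\mathcal F_k$-measurable and has dimension $o(n)$. Lemmas 2 and 7, with a union bound over $k$, give $|\operatorname{Proj}_{E_k}(\theta-m_k)|=o_{\mathbb P}(\sqrt n)$. Therefore
$$|P_{k+1}\theta|^2\ge\operatorname{dist}(\theta,E_k)^2=|\theta-m_k|^2-o_{\mathbb P}(n).$$
The inequality is an equality when $m_k\in V_{k+1}$. By Lemma 6,
$$t_{k+1}\ge F(t_k)-o_{\mathbb P}(1)\quad(k<K),\qquad t_{k+1}=F(t_k)+o_{\mathbb P}(1)\quad(Q\le k<K).$$

Fix a small $\varepsilon>0$. By (16), $F(t_{\rm amp}-\varepsilon)>t_{\rm amp}-\varepsilon$. Also $F$ is nondecreasing, and $t_0\to\sigma^2+\mathbb E\Theta^2/\delta\ge t_{\rm amp}$. By induction, with probability tending to one, $t_k\ge t_{\rm amp}-\varepsilon$ for all $k$. The errors do not accumulate, because the strict inequality absorbs them at each step.

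On $[t_{\rm amp}+\varepsilon,\infty)$, the function $t-F(t)$ is bounded below by a positive constant. So each of the last $\lceil\sqrt n\rceil$ steps lowers $t_k$ by a fixed amount while $t_k\ge t_{\rm amp}+\varepsilon$. Since $(t_k)$ is bounded and nonincreasing, $t_{K-1}\le t_{\rm amp}+\varepsilon$ with probability tending to one. This proves the first claim.

Finally,
$$|m_K-m_{K-1}|^2=|\theta-m_{K-1}|^2-|\theta-m_K|^2-2\langle\theta-m_K,m_K-m_{K-1}\rangle.$$
The difference of squared norms is $o_{\mathbb P}(n)$ by Lemma 6. The inner product is $o_{\mathbb P}(n)$ by Lemmas 2 and 7. ∎

## 5. Proof of Theorem 1

By a diagonal argument, part (a) follows once we prove
$$\liminf_n\mathcal R_n(Q_n,D_n)\ge\operatorname{mmse}(t_*)\qquad\text{whenever }Q_n+D_n=o(n).\tag{22}$$
Fixing the seed shows that it suffices to consider deterministic estimators.

### 5.1 The lower bound under (16)

Run the protocol of Section 4 and condition on $\mathcal F_K$. Put $x=\theta-m_{K-1}$, $P=P_K$ and $s=s_K$. Since $m_{K-1}\in V_K$, we have $P\hat x=e_K$. On $[-2R_0,2R_0]^p$, define
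$$b(x)=\frac1{\max\{\sigma^2+|P\hat x|^2,\ \sigma^2/2+|\hat x|^2\}},\qquad\mathcal E=\{|(I-P)\hat x|^2\le\sigma^2/2\}.$$

Choose $B$ large in terms of $R_0,\sigma,\delta$. Then $b\le B$ and $\Sigma_x\succeq B^{-1}I$ everywhere. If $|((I-P)x)_i|\le1$, then $|(Px)_i|\le2R_0+1$, so changing $x_i$ changes $|P\hat x|^2$ and $|\hat x|^2$ by $O(1/n)$. For $B$ large this gives $\iota_i(x)=1$. Hence
$$\sum_i(1-\iota_i)\le|(I-P)x|^2.\tag{23}$$

On $\mathcal E$ we have $b=\beta_K$, and so $P\Sigma_xP=\Sigma_K$. By Lemma 5, the unseen part of $\sqrt nX$ then has the conditional law of $GP$, with $G$ as in Section 3. Thus, given $\mathcal F_K$ and $\mathcal E$, the pair $(\hat\theta-m_{K-1},x)$ has the law of $(g(G),x)$ for a fixed polynomial $g$ of degree at most $D_n$.

We now check (1). Fix $\rho\in(\sqrt{F'(t_{\rm amp})},1)$, then a small $\eta$, then a much smaller $\varepsilon$. By Lemmas 6 and 8 and (18),
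$$\bar\beta_K|s|/\sqrt n\to\sqrt{F'(t_{\rm amp})}\quad\text{in probability}.$$
By Lemmas 7 and 8, with probability tending to one the conditional law of $x$ is $(2\varepsilon,\omega)$-flat with profile $s$.

Combine this with Lemma 2 for $V_K$, and with (18) and (21). With probability tending to one over $\mathcal F_K$, there is a set $\Omega$ of conditional probability at least $1-e^{-\omega''n}$ on which
$$|\bar x|^2+|q-s|^2+|(I-P)x|^2\le C\varepsilon^2n,\qquad b(x)|s|\le\rho\sqrt n.$$
Here $\omega''>0$ does not depend on $n$. By (23), condition (1) holds on $\Omega$ when $\varepsilon$ is small enough.

For small $\varepsilon$ and large $n$, every coordinate segment through a point of $\Omega$ lies in $\mathcal E$. Conditioning on $\mathcal E$ therefore leaves $\bar x$ and $q$ unchanged on $\Omega$, and can only increase the probability of $\Omega$. So Theorem 3 applies under this conditioning, and gives
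$$\mathbb E|g-x|^2\ge\mathbb E|x|^2-2\eta\sqrt n\,\|g\|+\|g\|^2\ge\mathbb E|x|^2-\eta^2n.$$

The discarded events have probability $o(1)$. Also, $|x|^2/p$ is bounded and tends to $\operatorname{mmse}(t_{\rm amp})$ in probability. Averaging over $\mathcal F_K$ and letting $\eta\downarrow0$ gives
$$\liminf_n\mathcal R_n(Q_n,D_n)\ge\operatorname{mmse}(t_{\rm amp})\qquad\text{under (16)}.\tag{24}$$

### 5.2 Removing boundedness and stability

If $\mu$ is a point mass, there is nothing to prove. Otherwise $t_*>\sigma^2$. Fix $t>\sigma^2$ with $F(t)>t$, and fix $\varepsilon>0$.

Let $\mu_R$ be $\mu$ conditioned on $[-R,R]$. Write $\operatorname{mmse}_R$ for its MMSE function, and put $\kappa_R=\mu([-R,R])$. Using the posterior mean for $\mu_R$ as an estimator under $\mu$ gives
$$\operatorname{mmse}(t)\le\kappa_R\operatorname{mmse}_R(t)+4\,\mathbb E[\Theta^2;|\Theta|>R].$$
So for large $R$, and all $\kappa<\kappa_R$ close enough to $\kappa_R$,
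$$\kappa\operatorname{mmse}_R(t)>\max\{\delta(t-\sigma^2),\ \operatorname{mmse}(t)-\varepsilon\}.\tag{25}$$

By Sard's theorem we may choose $\kappa$ so that $\delta'=\delta/\kappa$ is a regular value of
$$\psi(u)=\frac{\operatorname{mmse}_R(u)}{u-\sigma^2},\qquad u>\sigma^2.$$
Let $t'$ be the largest solution of $\psi(u)=\delta'$. By (25), $t'>t$. Since $\psi<\delta'$ to the right of $t'$, we have $\psi'(t')<0$, which says that $\operatorname{mmse}_R'(t')<\delta'$. Thus the model with parameters $(\mu_R,\delta')$ satisfies (16), and its AMP fixed point is $t'$.

With probability tending to one, at least $\lfloor\kappa p\rfloor$ coordinates of $\theta$ lie in $[-R,R]$. Let $I$ consist of the first $\lfloor\kappa p\rfloor$ such indices. Reveal $I$, $\theta_{I^c}$ and the columns $X_{I^c}$. Conditionally,
$$y-X_{I^c}\theta_{I^c}=X_I\theta_I+w$$
is an instance of the model with prior $\mu_R$ and ratio $\delta'$. Moreover, $\hat\theta_I$ is a $(Q_n,D_n)$-estimator for this instance. By (24) and (25),
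$$\liminf_n\mathcal R_n(Q_n,D_n)\ge\kappa\operatorname{mmse}_R(t')\ge\operatorname{mmse}(t)-\varepsilon.$$
Let $\varepsilon\downarrow0$, and let $t\to t_*$ within $\{F(t)>t\}$. This proves (22), and hence part (a).

### 5.3 Parts (b) and (c)

AMP uses two matrix–vector products per iteration. By [BM, Theorem 1], with Lipschitz denoisers $f_j$, its normalized squared error after iteration $j+1$ converges almost surely to
$$\epsilon_j=\mathbb E\big(f_j(\Theta+\tau_jZ)-\Theta\big)^2,\qquad\tau_0^2=\sigma^2+\mathbb E\Theta^2/\delta,\quad\tau_{j+1}^2=\sigma^2+\epsilon_j/\delta.$$
The iterates of $F$ started at $\tau_0^2$ decrease to $t_{\rm amp}$. Take a large fixed number of iterations, and choose smooth bounded Lipschitz $f_j$ close in $L^2$ to the posterior means. The loss is then uniformly integrable, so its expectation converges too. This proves (b).

If $t_*<t_{\rm amp}$, then $u\mapsto\operatorname{mmse}(u)/(u-\sigma^2)$ has a local maximum at $t_{\rm amp}$ with value $\delta$. A function on an interval has only countably many local maximum values, since each is its supremum over some interval with rational endpoints. This proves the first assertion of (c). The second follows from (a) and (b). ∎

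## References

[BDT] R.-D. Buhai, J. Ding, S. Tiegel. Computational-statistical gaps for improper learning in sparse linear regression. arXiv:2402.14103.

[BEHSWZ] A. Bandeira, A. El Alaoui, S. Hopkins, T. Schramm, A. Wein, I. Zadik. The Franz–Parisi criterion and computational trade-offs in high dimensional statistics. arXiv:2205.09727.

[BHSW] M. Braverman, E. Hazan, M. Simchowitz, B. Woodworth. The gradient complexity of linear regression. arXiv:1911.02212.

[BKMMZ] J. Barbier, F. Krzakala, N. Macris, L. Miolane, L. Zdeborová. Optimal errors and phase transitions in high-dimensional generalized linear models. *PNAS* 116 (2019).

[BM] M. Bayati, A. Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. *IEEE Trans. Inform. Theory* 57 (2011).

[Bo] E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model. *Comm. Math. Phys.* 325 (2014).

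[C] M. Celentano. Approximate separability of symmetrically penalized least squares in high dimensions: characterization and consequences. arXiv:1906.10319.

[CM] M. Celentano, A. Montanari. Fundamental barriers to high-dimensional regression with convex penalties. *Ann. Statist.* 50 (2022); arXiv:1903.10603.

[CMW] M. Celentano, A. Montanari, Y. Wu. The estimation error of general first order methods. arXiv:2002.12903.

[FJSW] D. Fu, C. Jones, Y. Sohn, A. Wein. Degree-$o(n)$ optimality of approximate message passing. arXiv:2611.35830.

[GWSV] D. Guo, Y. Wu, S. Shamai, S. Verdú. Estimation in Gaussian noise: properties of the minimum mean-square error. *IEEE Trans. Inform. Theory* 57 (2011).

[J] S. Janson. *Gaussian Hilbert Spaces.* Cambridge University Press, 1997.

[L] Z. Li. Almost sharp equivalence between approximate message passing and low-degree polynomials. arXiv:2609.06988.

[MWe] A. Montanari, A. Wein. Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. arXiv:2212.06996.

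[MWu] A. Montanari, Y. Wu. Statistically optimal first order algorithms: a proof via orthogonalization. arXiv:2201.05101.

[RP] G. Reeves, H. Pfister. The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. *IEEE Trans. Inform. Theory* 65 (2019).

[SW] T. Schramm, A. Wein. Computational barriers to estimation from low-degree polynomials. *Ann. Statist.* 50 (2022).
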